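\documentclass[10pt,leqno]{article}

\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\makeatletter
\renewcommand{\subsection}{\@startsection{subsection}{2}{0pt}%
{-3ex plus -1ex minus -0.2ex}{-2mm}{\normalfont\bfseries}}
\makeatother
\renewcommand{\labelenumi}{{\normalfont(\roman{enumi})}}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\qq}{{\mathfrak q}}
\newcommand{\pp}{{\mathfrak p}}
\newcommand{\so}{{\mathfrak{so}}}
\newcommand{\MM}{{\mathfrak M}}
\newcommand{\wt}{\widetilde}
\newcommand{\ol}{\overline}
\newcommand{\Sym}{\operatorname{Sym}}
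\newcommand{\End}{\operatorname{End}}
\newcommand{\NS}{\operatorname{NS}}
\newcommand{\SH}{\operatorname{SH}}
\newcommand{\Def}{\operatorname{Def}}

\title{Dilating correspondences on hyperk\"ahler fourfolds of
$K3^{[2]}$ type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\tableofcontents

\section{Introduction.}

Let $X$ be a complex projective hyperk\"ahler fourfold of $K3^{[2]}$
type, that is, a deformation of the Hilbert square of a $K3$ surface.
Let $\sigma$ be a holomorphic symplectic form on $X$, and let
$\sigma_i$ be its pullback to a power of $X$ under the $i$-th
projection. With no assumption on the Picard number of $X$ or on the
degree of a polarization, we prove

\begin{theorem}\label{main}
\begin{enumerate}
\item For every $\lambda=\pm 2^k$, $k\in\Z$, there is an irreducible
subvariety $\Gamma\subset X\times X$ of dimension $4$ which dominates
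both factors and on which $\sigma_2=\lambda\sigma_1$.
\item There is an irreducible subvariety $\Gamma\subset X\times X\times
X$ of dimension $6$ on which $\sigma_1+\sigma_2+\sigma_3=0$, which
dominates each factor, and whose three projections to $X\times X$ are
generically finite onto their images.
\end{enumerate}
\end{theorem}

A subvariety as in (i) is a {\em self-$K$-isocorrespondence} in the
sense of C.~Voisin \cite{V1}: on a resolution of $\Gamma$, the two
projections have the same ramification divisor. It multiplies the
volume form $\sigma^2\ol\sigma^2$ by $\lambda^4$. When $|\lambda|\neq
1$, it is thus a substitute for multiplication by an integer on an
abelian variety.

It is an open problem whether every projective manifold with trivial
canonical class has a self-$K$-isocorrespondence which dilates the
volume. Voisin \cite[\S 2]{V1} constructed one for varieties covered by
abelian varieties, for anticanonical divisors in rationally connected
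varieties, and for certain varieties of linear subspaces in complete
intersections. In type $K3^{[2]}$ this includes Hilbert squares,
fourfolds with a Lagrangian fibration, and the variety of lines on a
general cubic fourfold, where one gets the graph of a rational map of
degree $16$. Polarized fourfolds of $K3^{[2]}$ type form countably many
families of dimension $20$. To our knowledge, the varieties of lines
were the only one of these families for which the problem had been
solved. Theorem~\ref{main}~(i) solves it for every member of every
family.

A subvariety as in (ii) is a {\em triangle variety}, a notion also due
to Voisin \cite{V2}. The basic example, formed by triangles of lines on
a cubic fourfold, was studied by M.~Shen and C.~Vial \cite{SV}, and
\cite{V2} gives examples on other explicitly constructed families. In
Picard number one these constructions use an explicit projective model
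of the general member. No such model is known in large degree, where the
moduli spaces are typically of general type \cite{GHS}. Note that both
parts of the Theorem are identities between differential forms on
$\Gamma$. They do not follow from the existence of algebraic cycles with
a prescribed action on cohomology.

In place of a projective model we use a symplectic resolution. The
singular locus of O'Grady's moduli space of sheaves on a $K3$ surface
$S$ is the symmetric square of $S^{[2]}$. The whole picture deforms with
$S^{[2]}$. So, a deformation $X$ comes with a hyperk\"ahler tenfold $M$
and a contraction $M\to\ol M$ whose exceptional divisor lies over
$\Sym^2X$.

The tenfold contains two coisotropic subvarieties of codimension $3$
which are fibered over $X$. One lies over the diagonal in $\Sym^2X$, and
the reduced form on $X$ is $2\sigma$. The other lies over $X+R$, where
$R$ is a Lagrangian surface, and the reduced form is $\sigma$. We have
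to connect the fibers of the first subvariety with those of the second
by correspondences on $M$ which preserve the symplectic form.

This is possible because the Picard number of $M$ is at least $2$, even
when that of $X$ is $1$. If the relevant lattice of rank $2$ does not
represent zero, it has an isometry of infinite order, and the Torelli
theorem turns this isometry into a correspondence. If it does represent
zero, we use a correspondence made of rational curves. In both cases,
iteration isolates the extreme weight spaces in $H^6(M)$. The problem
then comes down to the non-vanishing of a few intersection numbers,
which we compute. A third coisotropic subvariety, fibered over the
square of a surface, gives the sign in (i) and the triangle variety. All
this is done for a very general $X$, and the remaining fourfolds are
reached by specialization.

Several ingredients have appeared before. Voisin \cite{V2} produces
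correspondences from algebraically coisotropic subvarieties by checking
that an intersection number is not zero. The cycles attached to
monodromy operators are due to D.~Huybrechts \cite{H}, and the
eigenvalue computation we apply to them is close to K.~Oguiso's for
automorphisms \cite{Og}. The most singular stratum of a moduli space was
used to study its locally trivial deformations by C.~Onorati, A.~Perego
and A.~Rapagnetta \cite{OPR}.

\medskip

The method depends on O'Grady's resolution, and it says nothing about
type $K3^{[n]}$ for $n\geq 3$. We also do not know whether odd primes
can occur in $\lambda$ for every $X$, and we do not claim that $\Gamma$
is the graph of a rational map.

\subsection{Notations.}
A form {\em vanishes on} a subvariety if it vanishes on its smooth
locus, and on a cycle if it vanishes on each component. We often omit
pullbacks from the notation. The Beauville--Bogomolov form of a
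hyperk\"ahler manifold is written $q(\alpha)=(\alpha,\alpha)$. The dual
class is $\qq=\sum\xi_i^2\in H^4$, where $\{\xi_i\}$ is an orthonormal
basis of $H^2$ over $\C$. If $X$ is of $K3^{[2]}$ type, then $b_2=23$,
$H^4(X)=\Sym^2H^2(X)$, and
\begin{equation}\label{fuj4}
\int_X\alpha^4=3q(\alpha)^2,\qquad
\int_X\qq\alpha^2=25q(\alpha),\qquad c_2(X)=\tfrac65\qq,
\end{equation}
see \cite{OG2}. If $M$ is of $OG10$ type, then $H^2(M,\Z)\cong
U^3\oplus E_8(-1)^2\oplus A_2(-1)$ has rank $24$, and
\begin{equation}\label{fuj10}
\int_M\alpha^{10}=945q(\alpha)^5,\qquad
\int_M\qq\alpha^8=3360q(\alpha)^4,\qquad c_2(M)=\tfrac32\qq,
\end{equation}
see \cite{R} and, for the last formula, \cite{BS}. In both cases the
second formula follows from the first by applying the Laplacian.

\section{Isogenous pairs.}

In this section we state the result on very general fourfolds from which
Theorem~\ref{main} will be deduced, and we give a numerical criterion
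for the existence of correspondences.

\begin{defn}
A {\em pair} $(Y,\tau)$ is a smooth connected projective variety with a
generically non-degenerate holomorphic $2$-form. Two pairs are {\em
isogenous}, written $(Y,\tau)\sim(Y',\tau')$, if there is a smooth
connected projective variety $W$ with generically finite surjective maps
$a:W\to Y$, $a':W\to Y'$ such that $a^*\tau=a'^*\tau'$.
\end{defn}

Taking a dominant component of a fiber product shows that isogeny is an
equivalence relation. It is compatible with rescaling the forms, and
with products, where the form on a product is the sum of the two
pullbacks.

\begin{lemma}\label{forms}
\begin{enumerate}
\item If a holomorphic form on a smooth projective variety vanishes on a
subvariety $Z$, then its pullback under any map from a smooth variety
with image in $Z$ is zero.
\item A holomorphic $2$-form $\phi$ on a compact K\"ahler manifold
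vanishes on an effective cycle $Z$ of pure dimension $m\geq2$ if and
only if $[Z]\cup\phi=0$.
\item Let $(Y,\tau)$, $(Y',\tau')$ be pairs of the same dimension. If
there are maps $a:W\to Y$, $a':W\to Y'$ from a smooth connected
projective variety with $a$ surjective and $a^*\tau=a'^*\tau'$, then the
pairs are isogenous.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Pullback of forms under a dominant map is injective. So we may
replace the source by a smooth variety dominating it, and then assume
that the map lifts to a resolution of $Z$.

(ii) Necessity is clear on a resolution. Conversely, let $\omega$ be a
K\"ahler form. Each component contributes a non-negative number to
$\int_Z\phi\ol\phi\,\omega^{m-2}$, and this number is zero only if
$\phi$ vanishes on the component.

(iii) Cut $W$ by general hyperplanes until $a$ becomes generically
finite. The top power of $a'^*\tau'=a^*\tau$ is then non-zero, so $a'$
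is generically finite and surjective.
\end{proof}

We call a polarized fourfold $(X,h)$ of $K3^{[2]}$ type {\em Hodge
generic} if the special Mumford--Tate group of $h^\perp\subset
H^2(X,\Q)$ is $SO(h^\perp)$. By the local Torelli theorem, this holds
outside a countable union of proper analytic subsets in the deformation
space of $(X,h)$. It implies that the Hodge structure $h^\perp$ is
simple, and that all Hodge classes in tensor powers of $H^2(X)$ are
$SO(h^\perp)$-invariant.

\begin{theorem}\label{gen}
Let $S$ be a projective $K3$ surface and $h$ an ample class on
$S^{[2]}$. For every sufficiently small Hodge generic deformation
$(X,h)$ of $(S^{[2]},h)$, there is a pair $(B,\tau)$ of dimension $2$
such that
$$
(X,2\sigma)\sim(X,\sigma)\sim(B,\tau)\times(B,\tau),\qquad
(B,\tau)\sim(B,-\tau).
$$
\end{theorem}

The middle isogeny is a surface decomposition in the sense of \cite{V2}.
For us it is an intermediate step, needed only for negative $\lambda$
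and for Theorem~\ref{main}~(ii). We prove Theorem~\ref{gen} in
Sections~\ref{corr}--\ref{three}, and we deduce Theorem~\ref{main} from
it in Section~\ref{last}.

\subsection{Reductions.}
Let $(M,\sigma)$ be a projective hyperk\"ahler manifold of dimension
$10$.

\begin{defn}
A {\em reduction} of $M$ onto a $4$-dimensional pair $(Y,\tau)$ is a
smooth connected projective variety $V$ of dimension $7$ with a map
$u:V\to M$ and a surjective map $a:V\to Y$ such that
$u^*\sigma=a^*\tau$. A general fiber $F$ of $a$ is called a {\em leaf}.
We write $[V]=u_*1\in H^6(M)$.
\end{defn}

An effective cycle $\Gamma$ of pure dimension $10$ on $M\times M$ will
be called {\em symplectic} if $\sigma_1-\sigma_2$ vanishes on it. Let
$\A\subset\End H^*(M,\R)$ be the algebra generated by the operators
$\Gamma_*$ for all symplectic cycles $\Gamma$.

\begin{prop}\label{chain}
Let $V_1$, $V_2$ be reductions of $M$ onto $(Y_1,\tau_1)$,
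$(Y_2,\tau_2)$, and let $F_1$ be a leaf of $V_1$. If
$\int_{F_1}A[V_2]\neq0$ for some $A\in\A$, then
$(Y_1,\tau_1)\sim(Y_2,\tau_2)$.
\end{prop}

\begin{proof}
We may assume that $A=\Gamma_{k*}\cdots\Gamma_{1*}$ for some symplectic
cycles $\Gamma_i$. Consider the projective algebraic set of chains
$(v_2,m_0,\dots,m_k,v_1)$ in $V_2\times M^{k+1}\times V_1$ such that
$$
m_0=u_2(v_2),\qquad (m_{i-1},m_i)\in\Gamma_i,\qquad m_k=u_1(v_1).
$$
By refined intersection theory, $A[V_2]$ is represented by a cycle
supported on the image of $u_2(V_2)$ under the set-theoretic composition
of the $\Gamma_i$. By assumption this image meets $u_1(F_1)$ for every
leaf $F_1$. Hence some component of the set of chains dominates $Y_1$.
On a resolution of this component, all the forms $m_i^*\sigma$ are equal
by Lemma~\ref{forms}~(i). Therefore the pullbacks of $\tau_1$ and
$\tau_2$ are equal, and Lemma~\ref{forms}~(iii) applies.
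\end{proof}

\section{Correspondences on O'Grady's tenfolds.}\label{corr}

Throughout this section $M$ is a projective manifold of $OG10$ type, and
$N\subset\NS(M)$ is a lattice of signature $(1,1)$. Choose isotropic
vectors $e,f\in N_\R$ with $(e,f)=1$. A reduction of $M$ with leaf $F$
is called {\em non-degenerate} if $\int_Fe^3\neq0$ and
$\int_Ff^3\neq0$.

\begin{theorem}\label{transport}
If $M$ has non-degenerate reductions onto $(Y_1,\tau_1)$ and onto
$(Y_2,\tau_2)$, then these pairs are isogenous.
\end{theorem}

\subsection{Weights.}\label{wts}
We use the following facts from \cite{LL}, \cite{Ve1}. The action of
$\so(H^2)=\Lambda^2H^2$ on $H^2=H^2(M,\R)$ extends to an action on
$H^*(M,\R)$ by derivations. This action is determined by the graded ring
structure, and it preserves the Poincar\'e pairing. A multiple of
$\sigma\wedge\ol\sigma\in\Lambda^2H^2_\C$ acts on each $H^{p,q}$ by
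$p-q$. The Poincar\'e pairing is non-degenerate on the subalgebra $\SH$
generated by $H^2$. We have $\SH^{2j}=\Sym^jH^2$ for $j\leq5$, and
$\alpha^6=0$ whenever $q(\alpha)=0$.

For $OG10$ type, $H^*(M)$ is the sum $V_{(5)}\oplus V_{(2,2)}$ of two
irreducible modules over the Looijenga--Lunts--Verbitsky algebra
$\so(4,22)$, the first of which is $\SH$ (\cite{dCRS}, \cite[Theorem
3.26]{GKLR}). We only need the consequence
\begin{equation}\label{h6}
H^4=\Sym^2H^2,\qquad H^6=\Sym^3H^2\oplus L,\qquad
L=H^6\cap\SH^\perp\cong\Sym^2_0H^2,
\end{equation}
where $\Sym^k_0$ is the irreducible module of traceless symmetric
tensors.

Define $\eta\in\so(H^2)$ by $\eta f=f$, $\eta e=-e$ and
$\eta(N^\perp)=0$. Its eigenvalues will be called {\em weights}. By
\eqref{h6}, the weights on $H^6$ are integers between $-3$ and $3$, and
the weight spaces for $-3$ and $3$ are spanned by $e^3$ and $f^3$.

Let $V$ be a non-degenerate reduction onto $(Y,\tau)$. Then
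$$
\int_M[V]\,e^3\sigma^2\ol\sigma^2=
\int_Fe^3\cdot\int_Y\tau^2\ol\tau^2\neq0.
$$
Since $e^3\sigma^2\ol\sigma^2$ has weight $-3$, the component of $[V]$
of weight $3$ is not zero. In the same way, its component of weight $-3$
is not zero. Thus by Proposition~\ref{chain}, Theorem~\ref{transport}
follows from

\begin{prop}\label{oper}
There is an $A\in\A$ which kills all the weight spaces in $H^6$ except
for one of the lines $\R e^3$, $\R f^3$, and maps this line onto $\R
f^3$.
\end{prop}

The proof depends on whether $N$ represents zero.

\subsection{The anisotropic case.}
Assume that it does not. By the theory of Pell's equation, $N$ has an
isometry $g$ with $gf=\nu f$, $ge=\nu^{-1}e$ and $\nu>1$. Replacing $g$
with a power, we may assume that it acts trivially on the discriminant
group of $N$. It then extends by the identity on $N^\perp$ to a Hodge
isometry of $H^2(M,\Z)$. The monodromy group of $M$ is the subgroup
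$O^+$ of index $2$ which preserves the orientation of positive
$3$-planes \cite{On}. So we may also assume that $g$ is a monodromy
operator.

Two markings of $M$ which differ by $g$ lie in the same component of the
marked moduli space and have the same period. By the Torelli theorem
they are equal or inseparable (\cite{Ve2}, \cite[Theorem 2.2]{Ma}).
Consequently, there is an effective cycle $\Gamma$ of pure dimension
$10$ on $M\times M$ such that $\Gamma_*$ is a ring automorphism of
$H^*(M)$ extending $g$ (\cite{H}, \cite[Theorem 3.2]{Ma}). The operator
$\Gamma_*$ commutes with multiplication by $\sigma$, which means that
$[\Gamma]\cup(\sigma_1-\sigma_2)=0$. By Lemma~\ref{forms}~(ii), $\Gamma$
is symplectic.

Write $\Gamma_*=k\circ\exp(\eta\log\nu)$. Then $k$ is a graded ring
automorphism which is trivial on $H^2$. Hence it is trivial on $\SH$ and
commutes with $\so(H^2)$, so that it acts on $L$ by a scalar. This
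scalar is $\pm1$, because $k$ preserves the form $\int xy\,\omega^4$,
which is non-degenerate on $L$ for a K\"ahler class $\omega$. It follows
that on $H^6$, the operators $\nu^{-3m}\Gamma_*^m$ converge to the
projection onto the weight space $\R f^3$. The image of $\A$ in $\End
H^6$ is a linear subspace, so it contains this limit.\qed

\subsection{The isotropic case.}
Assume now that $N$ represents zero. Both isotropic lines are then
rational, and we may take $f$ integral and primitive in $H^2(M,\Z)$. Let
$\pp=\Lambda^2(f^\perp)\subset\so(H^2)$ be the annihilator of $f$.

\begin{lemma}\label{cycle}
There is a symplectic cycle whose action $Z$ on $H^*(M,\R)$ has the
following properties:
\begin{enumerate}
\item $Z$ is self-adjoint for the Poincar\'e pairing;
\item $Z$ commutes with $\pp$ and with multiplication by any class in
$f^\perp$;
\item $Z(1)=0$, and $Z(e)=\mu f$ for some $\mu\neq0$.
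\end{enumerate}
\end{lemma}

\begin{proof}
We construct the cycle on the deformations of one particular tenfold,
and then carry it over to $M$.

{\em Step 1.} Take a $K3$ double plane with Picard group $\Z C$,
$C^2=2$. Let $M'$ be the symplectic resolution of the moduli space of
semistable sheaves with Mukai vector $(0,2C,2)$, and let $E'$ be the
exceptional divisor. By \cite{PR}, $M'$ is of $OG10$ type, and
$\NS(M')\cap E'^\perp$ has rank $2$. The latter lattice contains the
isotropic class $f'$ pulled back from the hyperplane class under the
support map $M'\to|2C|=\PP^5$.

The fiber over a smooth curve is an abelian variety. The integral curves
with one node form a hypersurface in $|2C|$; they come from the conics
simply tangent to the branch sextic. The fiber over such a curve is its
compactified Jacobian, and it does not meet $E'$. It is obtained from a
$\PP^1$-bundle over an abelian fourfold by gluing two disjoint sections
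with a non-zero translation. Thus the rational curves in it are the
images of the fibers of this bundle. They are smooth, and exactly one of
them passes through a general point.

Fix one such curve $\ell$. Its class $\beta$ is orthogonal to $E'$ and
to $f'$, so it is dual to a non-zero multiple of $f'$. Any small
deformation of $\ell$ in $M'$ lies in a nearby fiber of the support map.
Therefore the Hilbert scheme of $M'$ has dimension $4+4=8$ at $\ell$.

{\em Step 2.} We use the standard dimension count of \cite{Ran}; see
also \cite[\S 3]{CMP}. The Kuranishi space of $M'$ has dimension $22$.
The normal bundle of $\ell$ in the total space of the Kuranishi family
has rank $31$ and degree $-2$. Hence the Douady space of the total space
has dimension at least $29$ at $\ell$. It maps to the smooth
$21$-dimensional locus $\Def(M',f')$ where $f'$ stays of type $(1,1)$,
and the central fiber has dimension $8$. So near $\ell$, this map covers
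a neighborhood of the origin and has fibers of dimension $8$. The
evaluation map of the universal curve is finite near a general point of
$\ell$. Moreover, the components of the Douady space of a compact
K\"ahler manifold are compact \cite{F}.

For each small $t\in\Def(M',f')$ we thus obtain a compact connected
manifold $P$ of dimension $8$ and a flat family $\CC\subset P\times
M'_t$ of curves of class $\beta$. The general member is smooth and
rational, and the pushforward $D_t$ of $\CC$ to $M'_t$ is a non-zero
effective divisor. Let $Z_t$ be the pushforward of $\CC\times_P\CC$ to
$M'_t\times M'_t$. This cycle is effective and symmetric. It is
symplectic, since a holomorphic form on a $\PP^1$-bundle comes from the
base. Its action on cohomology is $[\CC]_*[\CC]^*$. In particular,
$$
Z_{t*}(1)=0,\qquad Z_{t*}(\alpha)=(\alpha\cdot\beta)[D_t]\quad
\text{for }\alpha\in H^2.
$$

There are countably many possible classes $[Z_t]$. So one of them, say
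$z$, occurs for a set of parameters $t$ which lies in no proper analytic
subset of a small ball in $\Def(M',f')$. For these $t$ the forms
$\sigma_t$ span $f'^\perp$. Hence $z_*$ commutes with multiplication by
$f'^\perp$, and the constant class $[D_t]$ is proportional to $f'$.
Further, $z$ is a Hodge class on the whole ball, so $z_*$ commutes with
all the elements $\sigma_t\wedge\ol\sigma_t$. By polarization it commutes
with all the elements $\sigma_t\wedge\ol\sigma_{t'}$, and these span
$\Lambda^2(f'^\perp)_\C$. So $z_*$ has properties (i)--(iii) with
respect to $f'$. These properties depend only on the line $\Q f'$, and
they are preserved by parallel transport.

{\em Step 3.} Let $\MM$ be a component of the moduli space of marked
manifolds of $OG10$ type which contains a marking of $M'$. Let $\Omega$
be the section of the period domain by the hyperplane $f'^\perp$. It has
two components, distinguished by the orientation of positive planes in
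$f'^\perp/f'$. Let $\Omega^+$ be the one containing the period of $M'$.
The period map of $\MM$ is a surjective local isomorphism. It is
injective over the dense set of points of $\Omega^+$ where the Picard
lattice has rank $1$, because this lattice then has no negative vectors
\cite[Theorem 2.2]{Ma}. Therefore the preimage $\MM^+\subset\MM$ of
$\Omega^+$ is connected.

The discriminant form of $H^2(M,\Z)$ has no non-zero isotropic elements,
so all primitive isotropic vectors have divisibility $1$. By Eichler's
criterion they form one orbit under the monodromy group $O^+$. Hence $M$
has a marking in $\MM$ which sends $\Q f$ to $\Q f'$. Split off two
hyperbolic planes from the lattice, with $f'$ in the first one. The
isometry which is $-1$ on these planes and $1$ on their complement lies
in $O^+$, preserves $\Q f'$, and interchanges the components of
$\Omega$. We may therefore assume that the marking of $M$ lies in
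$\MM^+$.

Transport $z$ along a path in $\MM^+$ from $M'$ to $M$, and cover the
path by finitely many small balls. Over each ball we have a continuous
family of K\"ahler forms, and the effective cycles of class $z$ have
locally bounded volume. By the Bishop compactness theorem (see
\cite{F}), the space of such cycles is proper over the ball. Its image
is thus a closed analytic subset. By Step 2 the image is the whole of
the first ball, and then, inductively, the whole of each of the others.
So $z$ is the class of an effective cycle on $M\times M$. This cycle is
symplectic by (ii) and Lemma~\ref{forms}~(ii).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{oper} in the isotropic case]
Write $Z=\sum Z_k$, where $Z_k$ raises weights by $k$. Since $\eta$
preserves $\pp$, $f^\perp$ and the Poincar\'e pairing, each $Z_k$
satisfies (i) and (ii) of Lemma~\ref{cycle}. We will repeatedly use the
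following fact. In a finite-dimensional $\so(H^2)$-module, a non-zero
$\pp$-invariant vector of weight $k$ is a highest weight vector which
generates $\Sym^k_0H^2$; in particular, $k\geq0$. Applying this to $\End
H^*(M)$, we see that $Z_k=0$ for $k<0$, that $Z_0$ commutes with
$\so(H^2)$, and that $Z_1$ is zero or generates a copy of $H^2$.

We claim that $Z_0$ and $Z_1$ vanish on $\SH$. As a module over
$\Sym(f^\perp)$, this algebra is generated by the powers $e^j$. Let
$k\leq1$. Then $Z_k(e^j)=0$ for $j\leq1$ by Lemma~\ref{cycle}~(iii). For
$j\geq2$ we have $\pp(e^j)\subset f^\perp\cdot e^{j-1}$. So by
induction, $Z_k(e^j)$ is a $\pp$-invariant vector of weight $k-j<0$, and
it vanishes.

By self-adjointness, $Z_0$ and $Z_1$ take values in $\SH^\perp$. Thus
$Z_0$ acts on $L$ by a scalar $z_0$. The module $H^2$ does not occur in
$\End L$, since $-1\in SO(H^2)$ acts trivially on the latter. Therefore
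$Z_1=0$ on $H^6$.

Next we find $Z_2$ on $\SH$. The class $Z_2(e^2)-2\mu ef$ is
$\pp$-invariant of weight $0$. By \eqref{h6}, it equals
$2\mu\epsilon\qq$ for some $\epsilon\in\R$. Let $\partial$ be the
derivation of the polynomial ring $\Sym H^2$ given by
$\partial\alpha=(\alpha,f)$, and set
$$
\Phi=f\partial+\epsilon\,\qq\,\partial^2.
$$
This operator raises weights by $2$ and commutes with $\pp$ and with
multiplication by $f^\perp$. The difference $Z_2(e^j)-\mu\Phi(e^j)\in
H^{2j}$ vanishes for $j\leq2$. For $j\geq3$ it is, by induction,
$\pp$-invariant of weight $2-j<0$, so it vanishes too. Hence $Z_2$
preserves $\SH$ and is induced there by $\mu\Phi$.

Since $e^6=0$, we get $6fe^5+30\epsilon\qq e^4=0$. By \eqref{fuj10},
$\int e^5f^5=120$ and $\int\qq e^4f^4=768$. Multiplying the relation by
$f^4$ and integrating, we find $\epsilon=-1/32$. Now $\partial\qq=2f$,
so that
\begin{gather*}
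\Phi(e^3)=3e^2f+6\epsilon\qq e,\qquad
\Phi(e^2f)=2ef^2+2\epsilon\qq f,\\
\Phi(\qq e)=2ef^2+(1+4\epsilon)\qq f,\qquad
\Phi(ef^2)=f^3,\qquad\Phi(\qq f)=2f^3.
\end{gather*}
It follows that $\Phi^3(e^3)=6(1+2\epsilon)(1+4\epsilon)f^3\neq0$.

Finally, set $Z'=Z$ if $z_0=0$, and $Z'=Z-Z^2/z_0$ otherwise. On $H^6$
the operator $Z'$ has no components of weight less than $2$, and its
component of weight $2$ agrees with $\mu\Phi$ on $\Sym^3H^2$. So
$A=Z'^3$ kills all the weight spaces in $H^6$ except for $\R e^3$, and
$A(e^3)=\mu^3\Phi^3(e^3)$ is a non-zero multiple of $f^3$.
\end{proof}

\section{The tenfold attached to a fourfold.}\label{ten}

Let $S$ be a projective $K3$ surface, and set $X_0=S^{[2]}$. Let $\ol
M_0$ be the moduli space of semistable sheaves on $S$ with Mukai vector
$(2,0,-2)$, for a generic polarization. We recall its structure from
\cite{OG1}, \cite{LS}.

The singular locus is $\Sigma_0\cong\Sym^2X_0$; let
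$\Delta_0\subset\Sigma_0$ be the diagonal. The blow-up $\pi:M_0\to\ol
M_0$ of the reduced subvariety $\Sigma_0$ is a hyperk\"ahler manifold of
$OG10$ type. Its exceptional divisor $E$ is irreducible, and it is a
smooth $\PP^1$-fibration over $\Sigma_0\setminus\Delta_0$. By
adjunction, $E$ has degree $-2$ on these fibers. The fibers of $\pi$
over $\Delta_0$ are smooth quadrics of dimension $3$. Moreover,
$q(E)=-6$, and $\pi^*$ identifies $H^2(\ol M_0,\Q)$ with $E^\perp$
(\cite{R}, \cite{PR}).

\begin{prop}\label{deform}
For every sufficiently small deformation $X$ of $X_0$, there is a
locally trivial deformation $\pi:M\to\ol M$ of $\pi:M_0\to\ol M_0$ in
which the singular locus of $\ol M$ is $\Sym^2X$. Furthermore, there is
a Hodge isometry $\alpha\mapsto\wt\alpha$ from $H^2(X,\Q)$ onto
$E^\perp\subset H^2(M,\Q)$ such that $\wt\alpha=\alpha_1+\alpha_2$ in
the cohomology of
$$
I=\{(m,x_1,x_2)\in M\times X\times X\mid\pi(m)=x_1+x_2\}.
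$$
\end{prop}

\begin{proof}
Let $\ol M_t$, $t\in T$, be the universal locally trivial deformation of
$\ol M_0$. Blowing up the singular loci $\Sigma_t$ gives a smooth family
$M_t$ with the same local structure as $M_0$. By \cite[\S 4]{BL}, this
identifies $T$ with the smooth hypersurface in the Kuranishi space of
$M_0$ where $E$ stays of type $(1,1)$. We take $T$ to be a small ball.

The spaces $\Sigma_t$ form a locally trivial deformation of $\Sigma_0$,
with local model $\C^4\times(\C^4/\pm1)$ along their singular loci
$\Delta_t$. Blowing up $\Delta_t$ gives a smooth proper family with a
relatively smooth divisor. So the complements $\Sigma_t\setminus
\Delta_t$ form a topologically trivial family, and the \'etale double
cover of $\Sigma_0\setminus\Delta_0$ extends to it. By the local model,
the normalizations of the $\Sigma_t$ in this cover form a smooth
deformation of $X_0\times X_0$. It carries an involution which extends
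the transposition.

Since $H^1(X_0,{\mathcal O})=H^0(X_0,T_{X_0})=0$, the Kuranishi family
of $X_0\times X_0$ is the square of that of $X_0$. It is universal, and
an isomorphism of deformations is determined by its restriction to the
central fiber. Therefore our deformation has the form $X_t\times X_t$,
and the involution is the transposition. Thus $\Sigma_t\cong\Sym^2X_t$.

After shrinking $T$, all classes in $H^2(\ol M_0,\Q)$ extend to the
total space. Restricting them to $\Sigma_t$, we get a map
$\rho:E^\perp\to H^2(X_t,\Q)$, constant in $t$, such that
$\gamma=\rho(\gamma)_1+\rho(\gamma)_2$ on $I$. Pull this identity back
to a resolution of the component of $I$ which dominates $X_t\times X_t$.
The symplectic form of $M_t$ does not vanish on the divisor $E$, so we
see that $\rho$ sends it to a non-zero class of type $(2,0)$. The
periods of the $M_t$ fill an open subset of the quadric $q=0$ in
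$\PP(E^\perp_\C)$. Hence $q(\rho\gamma)=\kappa q(\gamma)$ for some
constant $\kappa$. Taking for $\gamma$ the real part of the symplectic
form gives $\kappa>0$. By \eqref{fuj10} and \eqref{fuj4},
$$
-630\,q(\gamma)^4=\int_ME^2\gamma^8
=-\int_{X_t\times X_t}\big(\rho(\gamma)_1+\rho(\gamma)_2\big)^8
=-630\,\kappa^4q(\gamma)^4.
$$
So $\kappa=1$, and $\rho$ is a Hodge isometry between two spaces of
dimension $23$. Set $\wt\alpha=\rho^{-1}(\alpha)$. By the local Torelli
theorem, the family $X_t$ contains all small deformations of $X_0$.
\end{proof}

Let $h$ be an ample class on such an $X$, and set $d=q(h)$. Then $M$ is
projective by Huybrechts' criterion \cite{H}, and so $I$ is algebraic.
We equip $M$ with the form $\wt\sigma$. We take for $N$ the lattice
spanned by $E$ and an integral multiple of $\wt h$. The isotropic lines
in $N_\R$ are spanned by
$$
f_\pm=\wt h\mp cE,\qquad c=\sqrt{d/6}.
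$$
Write $\qq_{12}=\sum(\xi_i)_1(\xi_i)_2\in H^4(X\times X)$.

\begin{lemma}\label{cube}
Let $G$ be a smooth projective surface with a map to the complement of
the diagonal in $X\times X$, and let $F=G\times_{X\times X}I$. Then
$$
\int_Ff_\pm^3=\pm2c\int_G\Big(3(h_1+h_2)^2-\frac d{15}(\qq_1+\qq_2)
-\frac{2d}3\qq_{12}\Big).
$$
\end{lemma}

\begin{proof}
The map $F\to G$ is a smooth $\PP^1$-fibration. The pullback of $T_M$ to
$F$ has a filtration with quotients $T_{F/G}$, $T_{X\times X}$ and
${\mathcal O}(E)$. Hence $c_1(T_{F/G})=-E$, and on $F$ we have
$$
c_2(M)=\tfrac65(\qq_1+\qq_2)-E^2.
$$
On the other hand, the dual class of $M$ is $\sum\wt\xi_i^2-E^2/6$. So
\eqref{fuj10} gives
$$
c_2(M)=\tfrac32(\qq_1+\qq_2+2\qq_{12})-\tfrac14E^2.
$$
Comparing the two, we obtain $E^2=-\frac25(\qq_1+\qq_2)-4\qq_{12}$ on
$F$. Now expand $f_\pm^3$. The terms $\wt h^3$ and $\wt hE^2$ come from
$H^6(G)=0$. What remains is $\mp cE(3\wt h^2+c^2E^2)$, and $E$ has
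degree $-2$ on the fibers.
\end{proof}

\section{Three reductions.}\label{three}

In this section $(X,h)$ is as in Theorem~\ref{gen}, and $M$ is the
tenfold of Section~\ref{ten}.

\subsection{Curves and surfaces.}
By a theorem of F.~Charles, G.~Mongardi and G.~Pacienza, every
projective manifold of $K3^{[n]}$ type with $n\leq7$ contains a uniruled
divisor \cite[Theorem 1.2 and Remark 1.5]{CMP}. So there is a smooth
projective threefold $D$ with a map $j:D\to X$, generically finite onto
a divisor, and a map $b:D\to B$ onto a smooth projective surface, with
general fiber $\PP^1$. We have $j^*\sigma=b^*\tau$ for a holomorphic
form $\tau$ on $B$. Since $\sigma$ does not vanish on a divisor,
$(B,\tau)$ is a pair.

Two general fibers $C$, $C'$ of $b$ have disjoint images in $X$.
Otherwise some component of $D\times_XD$ would dominate $B\times B$, and
on it we would have both $\tau_1=\tau_2$ and $\tau_1\tau_2\neq0$, which
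is impossible.

Let $R\subset D$ be the preimage of a general very ample curve in $B$.
This is a smooth connected surface which maps generically finitely onto
its image in $X$, and $\sigma$ pulls back to zero on it.

Let $G$ be any smooth projective surface which maps to $X$ generically
finitely onto its image. The quadratic form $\int_G\alpha^2$ on $H^2(X)$
is a Hodge tensor. Since $X$ is Hodge generic, this form is the
orthogonal sum of $s_Gq$ on $h^\perp$ and $t_Gq$ on $\Q h$, for some
numbers $s_G$ and $t_G>0$. Thus
\begin{equation}\label{st}
\int_Gh^2=d\,t_G,\qquad\int_G\qq=t_G+22s_G.
\end{equation}
Since $\int_R\sigma\ol\sigma=0$, we have $s_R=0$.

\begin{lemma}\label{meet}
The image of any such surface $G$ meets $j(R)$.
\end{lemma}

\begin{proof}
By \eqref{fuj4}, $\int_X(h^2-\frac d{25}\qq)\alpha^2=2(h,\alpha)^2$,
while $\int_R\alpha^2=t_R(h,\alpha)^2/d$. As $H^4=\Sym^2H^2$, the class
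$j_*[R]$ is a positive multiple of $h^2-\frac d{25}\qq$. By \eqref{st},
its integral over $G$ is a positive multiple of $12t_G-11s_G$. So it is
enough to check that $s_G\leq t_G$.

Take the hyperk\"ahler metric whose K\"ahler form $\omega$ has class
$h$. Scale $\sigma$ so that its real part $\omega'$ is the K\"ahler form
of another complex structure for the same metric. Then $q(\omega')=d$.
By Wirtinger's inequality,
$$
d\,s_G=\int_G\omega'^2\leq2\operatorname{vol}(G)=\int_G\omega^2=d\,t_G.
\qedhere
$$
\end{proof}

\subsection{Proof of Theorem~\ref{gen}.}
We give three non-degenerate reductions of $M$. In each case $V$ maps to
$I$, so that the pullback of $\wt\sigma$ to $V$ equals that of
$\sigma_1+\sigma_2$ by Proposition~\ref{deform}.

First, let $V$ be the preimage in $M$ of the diagonal
$X\subset\Sym^2X$. This is a reduction onto $(X,2\sigma)$ whose leaves
are quadrics of dimension $3$. On a leaf, $\wt h$ is zero and $-E$ is
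ample. So the reduction is non-degenerate.

Second, let $V$ be a resolution of the component of $(X\times
R)\times_{X\times X}I$ which dominates $X\times R$. Projection to the
first factor makes it a reduction onto $(X,\sigma)$. The leaf over a
general point $x\notin j(R)$ is birational to the variety $F$ of
Lemma~\ref{cube} for $G=\{x\}\times R$. By \eqref{st},
$$
\int_Ff_\pm^3=\pm2c\Big(3-\frac1{15}\Big)d\,t_R\neq0.
$$

Third, let $V$ be a resolution of the component of $(D\times
D)\times_{X\times X}I$ which dominates $D\times D$. This is a reduction
onto $(B,\tau)\times(B,\tau)$. Its leaf is birational to the variety $F$
of Lemma~\ref{cube} for $G=C\times C'$. Set $m=h\cdot C>0$. Since $X$
has Picard number $1$, we have $\alpha\cdot C=m(\alpha,h)/d$. Hence
$\int_G\qq_{12}=m^2/d$, and
$$
\int_Ff_\pm^3=\pm2c\Big(6-\frac23\Big)m^2\neq0.
$$

By Theorem~\ref{transport}, the pairs $(X,2\sigma)$, $(X,\sigma)$ and
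$(B,\tau)\times(B,\tau)$ are isogenous.

It remains to change the sign of $\tau$. Choose $a:W\to X$ and
$(b_1,b_2):W\to B\times B$ which realize the last isogeny. A general
fiber of $b_1$ is a smooth surface, and $a$ is generically finite on it.
By Lemma~\ref{meet}, some component of $W\times_XR$ dominates $B$ under
$b_1$. On a resolution of this component we have
$b_1^*\tau+b_2^*\tau=a^*\sigma=0$. By Lemma~\ref{forms}~(iii),
$(B,\tau)\sim(B,-\tau)$.\qed

\section{Correspondences on fourfolds.}\label{last}

We treat the two parts of Theorem~\ref{main} together. For $\alpha\in
H^2(X)$, define classes $l(\alpha)$, $p(\alpha)$ on $X^r$ by
$$
\begin{array}{llll}
r=2,&l(\alpha)=\alpha_2-\lambda\alpha_1,&p(\alpha)=\alpha_1^2
&\text{in case (i)},\\[1mm]
r=3,&l(\alpha)=\alpha_1+\alpha_2+\alpha_3,&p(\alpha)=\alpha_1^2\alpha_2
&\text{in case (ii)}.
\end{array}
$$
Call an irreducible subvariety $\Gamma\subset X^r$ of dimension $2r$
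{\em good} if $l(\sigma)$ vanishes on it and $p(\sigma)$ does not.

A good subvariety has all the properties required in the Theorem. In
case (i) this is clear. In case (ii), the relations
$\sigma_1+\sigma_2+\sigma_3=0$ and $\sigma_i^3=0$ on $\Gamma$ imply that
$\sigma_i^2\sigma_j=\pm\sigma_1^2\sigma_2\neq0$ for all $i\neq j$. So
$\Gamma$ dominates each factor, and its image in each product of two
factors has dimension $6$.

\subsection{The very general fourfold.}\label{vg}
Let $X$ be as in Theorem~\ref{gen}. That theorem shows that $(X,\sigma)$
is isogenous to $(X,2\sigma)$ and to $(X,-\sigma)$. Hence it is
isogenous to $(X,\lambda\sigma)$ for every $\lambda=\pm2^k$. The image
of such an isogeny in $X\times X$ is good in case (i).

We also have $(X,\sigma)\sim(B,\tau)\times(B,-\tau)$. Pull this isogeny
back along the three projections $B^3\to B\times B$ with indices
$(1,2)$, $(2,3)$, $(3,1)$. We obtain a generically finite cover of $B^3$
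with three maps to $X$, on which
$$
\sigma_1=\tau_1-\tau_2,\qquad\sigma_2=\tau_2-\tau_3,\qquad
\sigma_3=\tau_3-\tau_1.
$$
The sum of these forms is zero, and
$\sigma_1^2\sigma_2=2\tau_1\tau_2\tau_3\neq0$. So the image of the cover
in $X^3$ is good in case (ii).

\begin{lemma}\label{flat}
Let $(X,h)$ be Hodge generic, and let $\Gamma\subset X^r$ be good. Then
\begin{enumerate}
\item $[\Gamma]\cup l(\alpha)=0$ for all $\alpha\in h^\perp$;
\item there is a constant $\kappa\neq0$ such that $\int_\Gamma
p(\alpha)p(\beta)=\kappa(\alpha,\beta)^r$ for all isotropic
$\alpha,\beta\in h^\perp_\C$.
\end{enumerate}
Conversely, on any polarized fourfold of $K3^{[2]}$ type, an effective
cycle of dimension $2r$ in $X^r$ with these two properties has a good
component.
\end{lemma}

\begin{proof}
Pulling back $l(\alpha)$ to a resolution of $\Gamma$ defines a morphism
of rational Hodge structures on $h^\perp$. It kills $\sigma$, and
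$h^\perp$ is simple, so it is zero. This proves (i). The polynomial
$\int_\Gamma p(\alpha)p(\beta)$ has bidegree $(r,r)$ and is
$SO(h^\perp)$-invariant. So it is a polynomial in $q(\alpha)$,
$q(\beta)$ and $(\alpha,\beta)$. Its value at $(\sigma,\ol\sigma)$ is
not zero, which gives (ii).

For the converse, (i) and Lemma~\ref{forms}~(ii) show that $l(\sigma)$
vanishes on all the components. Property (ii), applied to $\sigma$ and
$\ol\sigma$, shows that $p(\sigma)$ does not.
\end{proof}

\subsection{Specialization.}
We now remove the assumptions on $X$.

\begin{proof}[Proof of Theorem~\ref{main}]
Let $X$ be any projective fourfold of $K3^{[2]}$ type, and choose a
polarization $h$. The polarized manifolds deformation equivalent to
$(X,h)$ form a bounded family, and their deformations are unobstructed.
So they all occur in one smooth projective family ${\mathcal X}\to U$
which is complete at every point, with $U$ a smooth connected
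quasi-projective variety. By \cite[Proposition 7.1]{Ma}, one of the
fibers is the Hilbert square of a projective $K3$ surface.

By Subsection~\ref{vg}, every Hodge generic fiber close to this one has
a good subvariety. The corresponding points of $U$ are not contained in
a countable union of proper subvarieties. The relative Hilbert scheme of
the $r$-th fiber power of ${\mathcal X}$ has countably many connected
components, and each of them is projective over $U$. Therefore some
component ${\mathcal H}$ surjects onto $U$ and contains a good
subvariety for a Hodge generic fiber.

The cycle classes of the subschemes parametrized by ${\mathcal H}$ form
a flat section of the cohomology local system. Conditions (i) and (ii)
of Lemma~\ref{flat} are invariant under parallel transport, so they hold
at every point of ${\mathcal H}$. Taking a point over the given fourfold
$X$ and applying the last statement of the Lemma, we obtain a good
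subvariety of $X^r$.
\end{proof}

\begin{thebibliography}{GKLR}

\bibitem[BL]{BL} B. Bakker and C. Lehn, {\em A global Torelli theorem
for singular symplectic varieties}, J. Eur. Math. Soc. {\bf 23} (2021),
949--994.

\bibitem[BS]{BS} T. Beckmann and J. Song, {\em Second Chern class and
Fujiki constants of hyperk\"ahler manifolds}, arXiv:2201.07767.

\bibitem[CMP]{CMP} F. Charles, G. Mongardi, and G. Pacienza, {\em
Families of rational curves on holomorphic symplectic varieties and
applications to $0$-cycles}, arXiv:1907.10970.

\bibitem[dCRS]{dCRS} M. A. de Cataldo, A. Rapagnetta, and G. Sacc\`a,
{\em The Hodge numbers of O'Grady 10 via Ng\^o strings},
arXiv:1905.03217.

\bibitem[F]{F} A. Fujiki, {\em Closedness of the Douady spaces of
compact K\"ahler spaces}, Publ. RIMS {\bf 14} (1978), 1--52.

\bibitem[GHS]{GHS} V. Gritsenko, K. Hulek, and G. K. Sankaran, {\em
Moduli spaces of irreducible symplectic manifolds}, Compos. Math. {\bf
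146} (2010), 404--434.

\bibitem[GKLR]{GKLR} M. Green, Y.-J. Kim, R. Laza, and C. Robles, {\em
The LLV decomposition of hyper-K\"ahler cohomology}, arXiv:1906.03432.

\bibitem[H]{H} D. Huybrechts, {\em Compact hyperk\"ahler manifolds:
basic results}, Invent. Math. {\bf 135} (1999), 63--113; Erratum, {\bf
152} (2003), 209--212.

\bibitem[LL]{LL} E. Looijenga and V. Lunts, {\em A Lie algebra attached
to a projective variety}, Invent. Math. {\bf 129} (1997), 361--412.

\bibitem[LS]{LS} M. Lehn and C. Sorger, {\em La singularit\'e de
O'Grady}, J. Algebraic Geom. {\bf 15} (2006), 753--770.

\bibitem[Ma]{Ma} E. Markman, {\em A survey of Torelli and monodromy
results for holomorphic-symplectic varieties}, Complex and Differential
Geometry, Springer Proc. Math. {\bf 8} (2011), 257--322.

\bibitem[OG1]{OG1} K. O'Grady, {\em Desingularized moduli spaces of
sheaves on a $K3$}, J. Reine Angew. Math. {\bf 512} (1999), 49--117.

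\bibitem[OG2]{OG2} K. O'Grady, {\em Irreducible symplectic $4$-folds
numerically equivalent to $(K3)^{[2]}$}, Commun. Contemp. Math. {\bf 10}
(2008), 553--608.

\bibitem[Og]{Og} K. Oguiso, {\em A remark on dynamical degrees of
automorphisms of hyperk\"ahler manifolds}, Manuscripta Math. {\bf 130}
(2009), 101--111.

\bibitem[On]{On} C. Onorati, {\em On the monodromy group of
desingularised moduli spaces of sheaves on $K3$ surfaces},
arXiv:2002.04129.

\bibitem[OPR]{OPR} C. Onorati, A. Perego, and A. Rapagnetta, {\em
Locally trivial monodromy of moduli spaces of sheaves on $K3$ surfaces},
Trans. Amer. Math. Soc. {\bf 377} (2024).

\bibitem[PR]{PR} A. Perego and A. Rapagnetta, {\em Deformation of the
O'Grady moduli spaces}, J. Reine Angew. Math. {\bf 678} (2013), 1--34.

\bibitem[R]{R} A. Rapagnetta, {\em On the Beauville form of the known
irreducible symplectic varieties}, Math. Ann. {\bf 340} (2008), 77--95.

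\bibitem[Ran]{Ran} Z. Ran, {\em Hodge theory and deformations of maps},
Compositio Math. {\bf 97} (1995), 309--328.

\bibitem[SV]{SV} M. Shen and C. Vial, {\em The Fourier transform for
certain hyperk\"ahler fourfolds}, Mem. Amer. Math. Soc. {\bf 240}
(2016), no.~1139.

\bibitem[Ve1]{Ve1} M. Verbitsky, {\em Cohomology of compact
hyperk\"ahler manifolds and its applications}, Geom. Funct. Anal. {\bf
6} (1996), 601--611.

\bibitem[Ve2]{Ve2} M. Verbitsky, {\em Mapping class group and a global
Torelli theorem for hyperk\"ahler manifolds}, Duke Math. J. {\bf 162}
(2013), 2929--2986; Errata, {\bf 169} (2020).

\bibitem[V1]{V1} C. Voisin, {\em Intrinsic pseudo-volume forms and
$K$-correspondences}, The Fano Conference, Univ. Torino, 2004, 761--792;
arXiv:math/0212110.

\bibitem[V2]{V2} C. Voisin, {\em Triangle varieties and surface
decomposition of hyper-K\"ahler manifolds}, arXiv:1810.11848.

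\end{thebibliography}

\end{document}
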